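\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\UO}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
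\DeclareMathOperator{\im}{Im}

\title[Stability conditions, the Atiyah conjecture and cube complexes]{Stability conditions, the Atiyah conjecture\\ and cube complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a group that acts properly on a uniformly locally finite CAT(0) cube complex and whose finite subgroups have bounded order. We prove the strong Atiyah conjecture for $G$ over $\C$. The conjecture therefore holds for all cocompactly cubulated groups, in any dimension and with or without torsion, and for all their subgroups. No specialness, residual finiteness or splitting is assumed. The proof constructs a family of Bridgeland-type stability conditions on equivariant random cosheaves over the complex, and exhibits each $L^2$-Betti number as a limit of Euler characteristics of canonical truncations.
\end{abstract}

\maketitle

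\section{Introduction}

For a countable group $G$ whose finite subgroups have bounded order, write $\lcm(G)$ for the least common multiple of these orders and $\UO(G)$ for the ring of operators affiliated to the group von Neumann algebra. The \emph{strong Atiyah conjecture over $\C$} asserts that
\[
\dim_{\UO(G)}\big(\UO(G)\otimes_{\C[G]}M\big)\in\frac{1}{\lcm(G)}\Z
\]
for every finitely presented $\C[G]$-module $M$. It places the same restriction on the $L^2$-Betti numbers of free cocompact $G$-complexes.

The conjecture is known for Linnell's class of groups \cite{Lin}, for locally indicable groups \cite{JL} and, by recent work of Bunina, Miasnikov and Muliarchyk \cite{BMM}, for torsion-free subgroups of hyperbolic groups. Actions on trees have also been fruitful. S\'anchez-Peralta \cite{SP} proved that the conjecture passes to graphs of groups with finite edge groups. He conjectured that it holds for all groups of bounded torsion obtained from finite groups by directed unions and arbitrary graphs of groups, and this has been confirmed in \cite{Gr}.

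The higher-dimensional analogues of trees are CAT(0) cube complexes. Linnell, Okun and Schick \cite{LOS} treated right-angled Artin and Coxeter groups, and Schreve \cite{Sch} treated virtually compact special groups; complex coefficients are supplied by \cite{JZ}, and see \cite{FSP} for an algebraic counterpart. These arguments use finite quotients. A general cubulated group may be simple \cite{BM}, and it need not act on a tree without a fixed point. Our main result requires neither finite quotients nor splittings. A cube complex is \emph{uniformly locally finite} if its vertices have bounded valence.

\begin{thm}\label{thm:main}
Let $G$ be a group acting properly on a uniformly locally finite CAT(0) cube complex. If $\lcm(G)$ is finite, then $G$ satisfies the strong Atiyah conjecture over $\C$.
\end{thm}

Both finiteness hypotheses are automatic for a proper cocompact action.

\begin{cor}\label{cor:cubulated}
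Let $G$ be a subgroup of a group acting properly and cocompactly on a CAT(0) cube complex. Then $G$ satisfies the strong Atiyah conjecture over $\C$. If $G$ is torsion-free, the division closure of $\C[G]$ in $\UO(G)$ is a division ring.
\end{cor}

For instance, if $\Gamma$ is a simple group of Burger and Mozes, the corollary applies to $\Gamma\wr\Z/2$. This group is neither residually finite nor a subgroup of a hyperbolic group, and each of its actions on a tree has a fixed point.

Finite extensions are a well-known difficulty for the conjecture \cite{LS}. The class of groups in Theorem~\ref{thm:main} is closed under them, and this gives a further consequence.

\begin{cor}\label{cor:extension}
Let $G$ be a countable group with finite $\lcm(G)$, and let $N$ be a normal subgroup with $G/N$ elementary amenable. If $N$ acts properly on a uniformly locally finite CAT(0) cube complex, then $G$ satisfies the strong Atiyah conjecture over $\C$.
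\end{cor}

We outline the proof. A matrix over $\C[G]$ defines a two-term complex $E$ of equivariant cosheaves on the cube complex. We look for a morphism $F\to E$ that captures the $L^2$-homology in degree one and almost nothing else. The dimension of the kernel is then close to $-\chi(F)$, and this Euler characteristic lies in $\frac1{\lcm(G)}\Z$. To find $F$, we deform the Euler characteristic by giving a $k$-cube the weight $(z-1)^k$. For $z$ in the upper half-plane, the result is the central charge of a stability condition, and $F$ is a truncation of $E$ for $z$ near $0$. To compare this stability condition with $L^2$-homology, we cut objects into finite pieces at almost no cost in mass. The cutting is random, so we work with random cosheaves throughout. Since $F$ is canonical, the dimensions of its stalks are not random, and integrality survives.

Several ideas come from elsewhere. For trees, the link between stability and rank functions belongs to the theory of quivers \cite{King,Scho}, and the relation between masses and rank functions is discussed in \cite{CL}. Section~\ref{sec:stab} adapts Bridgeland's deformation theorem \cite{Bri} (see also \cite{Bay}) to real-valued dimensions. The weighted masses used there are those of \cite{Ike}. For $\Z^d$ acting on $\R^d$, the coherent--constructible correspondence \cite{FLTZ} relates cosheaves to sheaves on $(\mathbb P^1)^d$. Our central charge is modelled on the product stability conditions of Liu \cite{Liu}, and our phase estimates were suggested by those of Li \cite{Li}. The cutting procedure was suggested by the random field argument of Imry--Ma and Aizenman--Wehr \cite{AW}, and by spatial coupling in coding theory \cite{KRU}. We prove all the versions of these results that we need.

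\subsection*{Organization of the paper}
Section~\ref{sec:prelim} introduces random cosheaves and their $L^2$-Betti numbers. Section~\ref{sec:stab} contains the deformation theorem, which we use in Section~\ref{sec:cubes} to construct stability conditions on cube complexes. The decomposition into finite pieces occupies Section~\ref{sec:pieces}. The results above are proved in Section~\ref{sec:proof}, and Section~\ref{sec:comments} discusses their hypotheses.

\section{Preliminaries}\label{sec:prelim}

Until Section~\ref{sec:comments}, $G$ acts properly on a CAT(0) cube complex $X$ of valence at most $\Lambda$ and dimension at most $d$, where $\Lambda\geq2$ and $d\geq1$ are integers.

\subsection{Cube complexes}
We use the following standard facts about CAT(0) cube complexes \cite{Sag}. A hyperplane $h$ is a CAT(0) cube complex that separates the complex into two half-spaces. Its carrier is a convex subcomplex isomorphic to $h\times I$, where $I=[0,1]$. The distance between two vertices in the $1$-skeleton is the number of hyperplanes separating them. The vertex set of a convex subcomplex is an intersection of half-spaces.

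A \emph{$G$-complex} is a countable disjoint union $Y$ of locally finite CAT(0) cube complexes of dimension at most $d$, with a cubical $G$-action with finite cube stabilizers and an invariant orientation of the edges in which parallel edges agree. Each cube then has an initial vertex. We pass to the cubical subdivision of $X$ and orient each edge towards the barycentre of the larger cube. Thus we may assume that $X$ is a $G$-complex.

Let $Y^0$ be the vertex set of $Y$ and $H(Y)$ the disjoint union of its hyperplanes. The \emph{basic maps} to $Y$ are $Y^0\to Y$ and the carrier map $H(Y)\times I\to Y$. A basic map $f\colon W\to Y$ factors as
\[
W\xrightarrow{\ \iota\ }Y^f=\bigsqcup_{s\in\pi_0(W)}Y_s\xrightarrow{\ q\ }Y,
\]
where $Y_s$ is a copy of the component of $Y$ containing $f(s)$. Each component of $Y^f$ contains exactly one component of $W$, as a convex subcomplex. Let $\Y$ be the smallest family of $G$-complexes that contains $X$ and that contains $W$ and $Y^f$ for every basic map $f\colon W\to Y$ to one of its members. It is countable.

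\subsection{The probability space}
Let $L\geq1$ be an integer. Choose a random function $X^0\to\Z/2L$ whose value at one vertex is uniform and whose increments across the hyperplanes are independent uniform signs. Its distance to $0$ in the cycle $\Z/2L$ is a function $\beta\colon X^0\to\{0,\dots,L\}$, which we call a \emph{height of size $L$}. Its law is $G$-invariant, and it changes by $1$ along each edge. If $v,v'$ are at distance $D\geq1$ and $s\geq0$, then
\begin{equation}\label{eq:anti}
\mathbb P\big(|\beta(v)-\beta(v')|\leq s\big)\leq\frac{s+1}{\sqrt D}+\frac{3D}{L}.
\end{equation}
Indeed, unless $\beta(v)$ is within $D$ of $\{0,L\}$, the number $|\beta(v)-\beta(v')|$ is the absolute value of a sum of $D$ independent signs.

Let $\Omega_0$ be the probability $G$-space carrying the following independent data: a uniform \emph{label} $t_s\in[0,1]$ for each component $s$ of each member of $\Y$, and infinitely many heights of each size. The labels are almost surely distinct. In particular, the vertices and hyperplanes of $X$ have labels, which we use to make equivariant choices. Put $\Omega=\Omega_0^{\mathbb N}$, and read labels and heights from the first coordinate. The finitary permutations of the coordinates commute with $G$. By the Hewitt--Savage law, a measurable function invariant under all of them is almost surely constant. Null sets will be ignored.

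For a $G$-invariant measurable function $g(\sigma,\omega)$ of a cube of $Y$ and a point of $\Omega$, put
\[
\Av g=\sum_{\sigma\in G\backslash Y}\frac{1}{|G_\sigma|}\int_\Omega g(\sigma,\omega)\,d\omega .
\]

\subsection{Random cosheaves}
A \emph{cosheaf} $E$ on a $G$-complex $Y$ assigns to each cube $\sigma$ a measurable field $E_\sigma=(E^\omega_\sigma)_{\omega\in\Omega}$ of finite-dimensional complex vector spaces. It has measurable linear maps $E_\sigma\to E_\tau$ for the faces $\tau\subseteq\sigma$, compatible with composition, and a compatible $G$-action $E^\omega_\sigma\to E^{g\omega}_{g\sigma}$. We require that $|E|:=\Av\dim E_\sigma$ be finite.

Cosheaves form an abelian category, and $\D(Y)$ denotes its bounded derived category. We use homological degrees, so $[1]$ raises degrees by one. The \emph{norm} of an object is $\|E\|=\sum_n|H_n(E)|$. A function $\nu$ on objects is \emph{subadditive} if $\nu(E)\leq\nu(E')+\nu(E'')$ for every exact triangle $E'\to E\to E''$. The norm is subadditive. An object is \emph{built from} a finite list of objects if it is an iterated extension of them, each used once, in some order. For $z\in\C$ define the additive function
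\[
Z_z(E)=\Av\big(\chi(E_\sigma)(z-1)^{\dim\sigma}\big).
\]
It is a polynomial in $z$ of degree at most $d$.

For a subcomplex $B$, let $\C_B$ have stalk $\C$ on the cubes of $B$ and $0$ elsewhere, with identity maps within $B$. Let $(V_\sigma)$ be an equivariant family of fields with $\Av\dim V_\sigma<\infty$. Morphisms from $\bigoplus_\sigma V_\sigma\otimes\C_\sigma$ to $E$ are equivariant families of maps $V_\sigma\to E_\sigma$. Since stabilizers are finite, this direct sum is projective. Taking $V_\sigma=E_\sigma$ gives an epimorphism onto $E$ from a projective of norm at most $3^d|E|$, whose kernel is supported in lower dimension. Hence each $E\in\D(Y)$ is represented by a complex of such projectives whose terms have total norm at most $C_d\|E\|$. Its terms lie within $d$ degrees of the range in which $E$ has homology.

\begin{lem}\label{lem:limits}
Let $E_1\to E_2\to\cdots$ be morphisms whose cones have summable norms and have homology in a fixed finite range of degrees. There are an object $E_\infty$ and compatible morphisms $E_k\to E_\infty$ whose cones tend to $0$ in norm. Every compatible family of morphisms $E_k\to E'$ extends to $E_\infty$. The first assertion also holds with all arrows reversed.
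\end{lem}
\begin{proof}
Represent $E_1$ and the cones by projective complexes as above. Then $E_{k+1}$ is represented by adjoining the $k$th cone, or its shift in the reversed case, to the complex representing $E_k$. The norms are summable, so almost surely each stalk changes only finitely often. Let $E_\infty$ be the limiting complex. In the first case the maps are termwise split injections of projective complexes, so chain maps representing $E_k\to E'$ can be chosen to extend one another.
\end{proof}

A basic map $f$ has an exact pushforward $(f_*A)_\sigma=\bigoplus_{f(\tau)=\sigma}A_\tau$, and so do $\iota$ and $q$. These functors preserve the norm and $Z_z$. A cosheaf on $H(Y)\times I$ is a diagram $E_0\leftarrow E_e\to E_1$ of cosheaves on $H(Y)$. Consider the diagrams
\[
\begin{aligned}
\mathsf v_0&=(\C\leftarrow0\to0), &\qquad \mathsf h_0&=(\C\leftarrow\C\to0),\\
\mathsf c&=(\C\leftarrow\C\to\C), & \mathsf o&=(0\leftarrow\C\to0),
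\end{aligned}
\]
and the mirror images $\mathsf v_1,\mathsf h_1$. They describe a vertex and the half-open, closed and open intervals. Tensoring with them defines functors $\boxtimes\mathsf v_j$, $\boxtimes\mathsf h_j$, $\boxtimes\mathsf c$, $\boxtimes\mathsf o$ from $\D(H(Y))$ to $\D(H(Y)\times I)$. These multiply $Z_z$ by $1$, $z$, $z+1$, $z-1$ respectively. We call these functors, together with $\iota_*$ and $q_*$, the \emph{basic functors}.

Define $r\colon\D(Y)\to\D(H(Y))$ by $(rE)_{\sigma\cap h}=E_\sigma$ for each hyperplane $h$ crossing $\sigma$. Then
\begin{equation}\label{eq:derivative}
Z_z(rE)=\frac{d}{dz}Z_z(E).
\end{equation}
With $f$ the carrier map, we have the following adjunctions.
\begin{equation}\label{eq:adjoints}
\begin{array}{l|l|l}
\text{functor}&\text{left adjoint}&\text{right adjoint}\\ \hline
r& f_*(-\boxtimes\mathsf c)& f_*(-\boxtimes\mathsf o)\\
E\mapsto E_e&\boxtimes\mathsf c&\boxtimes\mathsf o\\
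E\mapsto E_j&\boxtimes\mathsf v_j&\boxtimes\mathsf h_j\\
E\mapsto K_jE:=\cone(E_e\to E_j)&\boxtimes\mathsf h_{1-j}[-1]&\boxtimes\mathsf v_j
\end{array}
\end{equation}
The first three rows are adjunctions between exact functors on cosheaves. The last follows from the short exact sequences $\mathsf v_j\to\mathsf c\to\mathsf h_{1-j}$ and $\mathsf v_j\to\mathsf h_j\to\mathsf o$. The functors $\boxtimes\mathsf v_j$, $\boxtimes\mathsf h_j$, $\boxtimes\mathsf c$, $\boxtimes\mathsf o$ are fully faithful, and their images are defined respectively by
\begin{equation}\label{eq:images}
E_e=E_{1-j}=0,\quad K_jE=E_{1-j}=0,\quad K_0E=K_1E=0,\quad E_0=E_1=0.
\end{equation}

\subsection{\texorpdfstring{$L^2$}{L2}-Betti numbers}
We refer to \cite[Chapters 6 and 8]{Luck} for dimension theory. Let $\UO$ be the ring of operators affiliated to $L^\infty(\Omega)\rtimes G$. The measurable sections of a cosheaf $E$ on $X$ form a cellular chain complex over the algebraic crossed product $L^0(\Omega)\rtimes G$. Extend scalars to $\UO$. The term belonging to the orbit of $\sigma$ is induced from the von Neumann regular ring $L^0(\Omega)\rtimes G_\sigma$. It therefore depends exactly on $E$, and its dimension is $|G_\sigma|^{-1}\int\dim E_\sigma$. Passing to total complexes, let $b_n(E)$ be the dimension of the $n$th homology, for $E\in\D(X)$. Exact triangles give long exact sequences, so each $b_n$ is subadditive. Moreover,
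\begin{equation}\label{eq:euler}
\sum_nb_n(E)\leq\|E\|,\qquad\sum_n(-1)^nb_n(E)=Z_0(E).
\end{equation}
If $E$ does not depend on $\omega$, these are the usual $L^2$-Betti numbers of its chain complex over $\C[G]$, since induction from $\UO(G)$ to $\UO$ is exact and preserves dimension.

Let $\N\subseteq\D(X)$ be the triangulated subcategory generated by the objects $f_*(A\boxtimes\mathsf h_j)$, where $f$ is the carrier map. The chain complex of such a generator is the cone of an isomorphism, so all $b_n$ vanish on $\N$. An object is \emph{elementary} if it is joined to an object supported on $X^0$ by a finite zigzag of morphisms with cones in $\N$.

\begin{lem}\label{lem:elementary}
\begin{enumerate}[label=(\roman*)]
\item Let $A_c\subseteq B_c$ be nonempty finite convex subcomplexes of $X$ of bounded size, and let $V_c$ be vector spaces, forming an equivariant measurable family such that $\bigoplus_cV_c\otimes\C_{B_c}$ has finite norm. Then $\bigoplus_cV_c\otimes(\C_{B_c}/\C_{A_c})\in\N$.
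\item An object supported on an equivariant random subcomplex of $X$ whose components have bounded diameter is elementary.
\end{enumerate}
\end{lem}
\begin{proof}
(i) If $A_c\neq B_c$, choose a minimal half-space of $B_c$ disjoint from $A_c$, breaking ties by labels. By minimality it is one side of the carrier of its hyperplane $h$ in $B_c$. The opposite half-space spans a convex subcomplex $B'_c\supseteq A_c$, and $\C_{B_c}/\C_{B'_c}=\C_h\boxtimes\mathsf h_j$ for some $j$. Thus $\bigoplus V_c\otimes(\C_{B_c}/\C_{B'_c})\in\N$. Repeat this a bounded number of times.

(ii) Represent the object by a projective complex supported on the same subcomplex. For a component $c$, let $B_c$ be its convex hull and $v_c$ its vertex of largest label. The hulls have bounded size. Replace each summand $V_\sigma\otimes\C_\sigma$ with $\sigma\subseteq c$ by $V_\sigma\otimes\C_{B_c}$, keeping the matrices of the differential. This embeds our complex in $\bigoplus_cV_c\otimes\C_{B_c}$, where each $V_c$ is a complex of vector spaces. The latter also contains $\bigoplus_cV_c\otimes\C_{v_c}$. Both quotients lie in $\N$ by (i).
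\end{proof}

\section{Stability conditions and their deformations}\label{sec:stab}

In this section $\D=\D(Y)$ for a $G$-complex $Y$. Since dimensions are real, an object may have a continuum of phases. We therefore state Bridgeland's axioms in terms of t-structures.

Consider an additive function $Z\colon K_0(\D)\to\C$ and t-structures $(\D_{\geq\psi},\D_{<\psi})$ for $\psi\in\R$. Put $\D[a,b)=\D_{\geq a}\cap\D_{<b}$, and assume the following.
\begin{enumerate}[label=(S\arabic*)]
\item The subcategories $\D_{\geq\psi}$ decrease with $\psi$, we have $\D_{\geq\psi+\pi}=\D_{\geq\psi}[1]$, and each object lies in some $\D[a,b)$.
\item If $0\neq E\in\D[a,b)$ and $b-a\leq\pi$, then $Z(E)\in\R_{>0}\,e^{i\varphi}$ for some $\varphi\in[a,b)$.
\end{enumerate}
Each $E$ has truncation triangles $E_{\geq\psi}\to E\to E_{<\psi}$. For any partition of $\R$ into intervals $[\psi_j,\psi_{j+1})$, it is built from its finitely many nonzero \emph{slices} $E_{[\psi_j,\psi_{j+1})}$. By (S2), subdividing a slice of small width $h$ changes the sum of the numbers $|Z|$ by a factor between $1$ and $1/\cos h$. So the measures $\sum_j|Z(E_{[\psi_j,\psi_{j+1})})|\,\delta_{\psi_j}$ converge weakly, as the mesh tends to $0$, to a finite measure $\mu_E$. It is additive over slices and direct sums, and $Z(E)=\int e^{i\varphi}d\mu_E$. The \emph{mass} of $E$ is $m(E)=\mu_E(\R)$.

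\begin{defn}
These data form a \emph{stability condition} $\St$ with \emph{central charge} $Z$ and \emph{constant} $C\geq1$ if, in addition,
\begin{enumerate}[label=(S\arabic*),start=3]
\item $C^{-1}\|E\|\leq m(E)\leq C\|E\|$ for all $E$, and the objects of $\D[0,\pi)$ have homology in degrees $[-C,C]$.
\end{enumerate}
The distance $\dist(\St,\St')$ is the infimum of the $a\geq0$ such that $\D_{\geq\psi+a}\subseteq\D'_{\geq\psi}\subseteq\D_{\geq\psi-a}$ for all $\psi$.
\end{defn}

The \emph{standard} stability condition has central charge $Z_2$, and its $\D_{\geq\psi}$ consists of the $E$ with $H_n(E)=0$ whenever $n\pi<\psi$. Its mass is the norm.

For any stability condition, put
\[
\ell_\psi(E)=\im\big(e^{-i\psi}Z(E_{[\psi,\psi+\pi)})\big)=\int_\psi^{\psi+\pi}\sin(\varphi-\psi)\,d\mu_E(\varphi).
\]
This is a nonnegative additive function on the heart $\D[\psi,\psi+\pi)$, composed with the homological functor to that heart. Hence $\ell_\psi$ is subadditive. For real $t$, the weighted mass $m^{(t)}(E)=\int e^{t\varphi}d\mu_E$ is a constant multiple of $\int e^{t\psi}\ell_\psi(E)\,d\psi$. Thus $m^{(t)}$, and in particular $m$, is subadditive.

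\begin{lem}\label{lem:closed}
Suppose that $E$ is joined to objects $E_k\in\D[a,b)$ by morphisms whose cones tend to $0$ in norm. Then $E\in\D[a-\eps,b+\eps)$ for all $\eps>0$.
\end{lem}
\begin{proof}
By subadditivity and (S3), $\ell_\psi(E)=0$ whenever $[\psi,\psi+\pi)$ misses $[a,b)$. So $\mu_E$ is supported in $[a,b]$. Nonzero slices have positive mass.
\end{proof}

Let $\A_\psi=\D[\psi-\frac\pi2,\psi+\frac\pi2)$. The t-structures $(\mathcal P,\mathcal Q)$ with $\D_{\geq\psi+\pi/2}\subseteq\mathcal P\subseteq\D_{\geq\psi-\pi/2}$ correspond bijectively, by tilting, to torsion pairs $(\mathcal P\cap\A_\psi,\mathcal Q\cap\A_\psi)$ in the abelian category $\A_\psi$ \cite{HRS,Pol}. Torsion classes are closed under quotients. So for two such t-structures,
\begin{equation}\label{eq:compare}
\mathcal P\cap\mathcal Q'=0\quad\Longrightarrow\quad\mathcal P\subseteq\mathcal P'.
\end{equation}

\begin{lem}\label{lem:unique}
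Two stability conditions with the same central charge and at distance less than $\pi/2$ are equal.
\end{lem}
\begin{proof}
A nonzero object of $\D_{\geq\psi}\cap\D'_{<\psi}$ would lie in both $\D[\psi,\psi+\frac\pi2)$ and $\D'[\psi-\frac\pi2,\psi)$, contrary to (S2). Apply \eqref{eq:compare} and symmetry.
\end{proof}

\begin{prop}\label{prop:deform}
Let $\St$ have central charge $Z$ and constant $C$. Let $Z'$ be additive, with $|Z'(E)-Z(E)|\leq\eta\,m(E)$ for all $E$, where $0<\eta\leq1/100$. Then there is a stability condition $\St'$ with central charge $Z'$ and constant $2C$, at distance at most $2\eta$ from $\St$. With $\theta_\psi=\im(e^{-i\psi}Z')$, its t-structure at $\psi$ is the tilt of $\A_\psi$ at
\[
\begin{aligned}
\T_\psi&=\{E\in\A_\psi:\theta_\psi\geq0\text{ on all quotients of }E\},\\
\F_\psi&=\{E\in\A_\psi:\theta_\psi<0\text{ on all nonzero subobjects of }E\}.
\end{aligned}
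\]
\end{prop}

It follows from this description that the torsion part of $E\in\A_\psi$ maximizes $\theta_\psi$ among the subobjects of $E$.

\begin{proof}
We first show that $(\T_\psi,\F_\psi)$ is a torsion pair. Rotate so that $\psi=0$, omit the subscript, and put $a=2\eta$. Both classes are closed under extensions, $\T$ is closed under quotients, and $\operatorname{Hom}(\T,\F)=0$. Since $\sin a>\eta$, we have $\D[a,\frac\pi2)\subseteq\T$ and $\D[-\frac\pi2,-a)\subseteq\F$. Hence $\T\subseteq\D_{\geq-a}$ and $\F\subseteq\D_{<a}$, and it suffices to decompose an object $E\in\D[-a,a)$.

Call $B\subseteq E$ \emph{strict} if $B$ and $E/B$ lie in $\D[-a,a)$. Given any $B\subseteq E$, first enlarge it to the preimage of $(E/B)_{\geq a}$, and then pass to the truncation in $\D_{\geq-a}$. The result is strict and $\theta$ has not decreased. If $B\in\T$, the result lies in $\T$ and contains $B$. The function $\re Z$ is nonnegative on $\A$, and $m\leq2\re Z$ on $\D[-a,a)$. So the supremum $M$ of $\theta$ on the subobjects of $E$ is finite. Also, the successive quotients of a monotone sequence of strict subobjects lie in $\D[-a,a)$ and have summable masses. By Lemmas~\ref{lem:limits} and~\ref{lem:closed}, such a sequence has a limit. The limit and the cones of its maps to or from $E$ and the terms of the sequence lie in $\D[-2a,2a)$. It is therefore a subobject of $E$, comparable with all the terms. Both $Z$ and $\theta$ pass to the limit.

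Every strict $B_1\subseteq E$ contains a subobject in $\T$ on which $\theta\geq\theta(B_1)$. Indeed, choose $B_{k+1}$ strict in $B_k$, with $\theta(B_{k+1})\geq\theta(B_k)$ and with $\theta(B_{k+1})$ within $1/k$ of the supremum over the subobjects of $B_k$. No subobject of the limit has larger $\theta$ than the limit, which therefore lies in $\T$.

The subobjects of $E$ lying in $\T$ form a directed set on which $\theta$ and $\re Z$ are nondecreasing. Choose an increasing sequence of strict ones along which $\theta\to M$ and $\re Z$ tends to its supremum on this set. Its limit $S$ has $\theta(S)=M$, so $S\in\T$. Suppose that $B\subseteq E/S$ has $\theta(B)\geq0$. Its preimage in $E$ also maximizes $\theta$, so it lies in $\T$. Then $B\in\T\subseteq\D[-a,\frac\pi2)$ and $\re Z(B)=0$, whence $B=0$. Thus $E/S\in\F$.

The tilts satisfy $\D_{\geq\psi+a}\subseteq\D'_{\geq\psi}\subseteq\D_{\geq\psi-a}$ and are compatible with the shift. They are clearly nested for $\psi'\geq\psi+2a$. Let $\psi<\psi'<\psi+2a$. On a nonzero object of $\D[\psi-5a,\psi+5a)$, the number $Z'$ is nonzero and has argument within $\pi/4$ of $\psi$. A nonzero object of $\D'_{\geq\psi'}\cap\D'_{<\psi}$ would have $\theta_{\psi'}\geq0>\theta_\psi$, which is therefore impossible. By \eqref{eq:compare}, (S1) holds. A nonzero object of $\D'[\psi,\psi')$ has $\theta_\psi\geq0>\theta_{\psi'}$. This gives (S2) for short intervals, and slicing gives it in general. Finally, $m$ and $m'$ agree within a factor $2$ on narrow slices for either structure. Subadditivity gives $\frac12m\leq m'\leq2m$, and (S3) follows.
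\end{proof}

\section{Stability conditions on cube complexes}\label{sec:cubes}

Let $\HH$ be the open upper half-plane.

\begin{thm}\label{thm:stability}
There are stability conditions $\St_z$ on $\D(X)$, for $z\in\HH$, with central charge $Z_z$, that are invariant under finitary permutations of the coordinates of $\Omega$. Write $m_y$ for the mass of $\St_{iy}$. For $0<y'\leq y\leq1$ the following hold.
\begin{enumerate}[label=(\roman*)]
\item $m_{y'}(E)\leq m_y(E)\leq2^d\|E\|$ for all $E$.
\item A cosheaf $V$ supported on $X^0$ has $\mu_V=|V|\,\delta_0$.
\item If $E\in\N$, then $m_y(E)\to0$ as $y\to0$.
\item $\dist(\St_{iy},\St_{iy'})\leq4d^2\log(y/y')$.
\end{enumerate}
\end{thm}

We deform the standard stability conditions on all members of $\Y$ simultaneously. A functor is \emph{exact of degree $\alpha$} if it sends $\D_{\geq\psi}$ to $\D_{\geq\psi+\alpha}$ and $\D_{<\psi}$ to $\D_{<\psi+\alpha}$ for all $\psi$.

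\begin{defn}
An \emph{admissible system} at $z\in\HH$ consists of stability conditions on the $\D(Y)$, $Y\in\Y$, with central charge $Z_z$ and a common constant. They must be standard when $\dim Y=0$. Each basic functor must be exact of degree $0$, $\arg z$, $\arg(z+1)$ or $\arg(z-1)$, according to the factor by which it multiplies $Z_z$. Arguments are taken in $[0,\pi)$.
\end{defn}

The distance between two systems is the supremum of the distances over $\Y$.

Suppose that a functor $W$ has left and right adjoints that are exact of degrees $\alpha$ and $\alpha'$. Orthogonality in the t-structures gives
\begin{equation}\label{eq:window}
W\big(\D[a,b)\big)\subseteq\D[a-\alpha',b-\alpha).
\end{equation}
In an admissible system this applies to each row of \eqref{eq:adjoints}. The differences $\alpha'-\alpha$ are $\arg(z-1)-\arg(z+1)$, $\arg z$ and $\pi-\arg z$. All three are \emph{less than $\pi$}, and the construction rests on this fact.

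We shall twice use the following remark. In a truncation triangle $B\to E\to B'$, a summand $B''$ of $B$ on which the first map vanishes is zero, because $B''[1]$ is then a summand of $B'$.

\begin{lem}\label{lem:lift}
Let $q\colon Y^f\to Y$ come from a basic map with $Y\in\Y$, and let $A\in\D(Y^f)$. For any t-structure on $\D(Y)$, the truncation triangle $B\to q_*A\to B'$ is the image of a triangle $A_1\to A\to A_2$.
\end{lem}
\begin{proof}
Let $\Theta$ be the endomorphism of $q_*A=\bigoplus_sA_s$ that multiplies the contribution of the component $s$ by its label $t_s$. By functoriality it induces an endomorphism $\Theta_B$ of $B$. Represent $B$ by a projective complex, and represent $\Theta_B$ and $\phi\colon B\to q_*A$ by chain maps. Then $\phi\Theta_B-\Theta\phi=\partial h+h\partial$ for some homotopy $h$.

For each $\omega$, the complex $B$ is the direct sum of the generalized eigenspaces $B_\lambda$ of $\Theta_B$. If $\lambda\neq t_s$, then $\Theta_B-t_s$ is an invertible chain map on $B_\lambda$. So the component $B_\lambda\to A_s$ of $\phi$ is null-homotopic, through the corresponding component of $h(\Theta_B-t_s)^{-1}$. These homotopies have a stalkwise finite sum, which is measurable and equivariant. We may thus assume that $\phi$ only has components $B_{t_s}\to A_s$. The restrictions of the $B_{t_s}$ to $Y_s$ form an object $A_1\in\D(Y^f)$ with a map to $A$. Now $B=q_*A_1\oplus B''$ and $\phi$ vanishes on $B''$. Hence $B''=0$.
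\end{proof}

\begin{lem}\label{lem:open}
Given an admissible system at $z$, the deformations with central charge $Z_{z'}$ provided by Proposition~\ref{prop:deform} form an admissible system whenever $z'$ is close to $z$. The permitted radius is uniform when the constant is bounded and $z$ ranges over a compact subset of $\HH$.
\end{lem}
\begin{proof}
By (S3) the proposition applies with $\eta=O(|z'-z|)$. Lemma~\ref{lem:unique} deals with $\dim Y=0$. Let $\Phi$ be a basic functor, of degree $\alpha$ at $z$ and expected degree $\alpha'$ at $z'$. Let $a=O(|z'-z|)$ exceed both $|\alpha'-\alpha|$ and the distance between the old and new systems. Then $\Phi$ is exact for the new systems up to an error $3a$. It therefore suffices to consider $A$ in $\D'[\psi-3a,\psi)$ or in $\D'[\psi,\psi+3a)$. Let
\[
B\to\Phi A\to B'
\]
be the new truncation triangle at $\psi+\alpha'$. Both $B$ and $B'$ lie in the old subcategory $\D[\psi+\alpha-8a,\psi+\alpha+8a)$.

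We claim that this triangle is the image of a triangle $A_1\to A\to A_2$. For $q_*$ this is Lemma~\ref{lem:lift}. Let $W$ be one of the functors in the first column of \eqref{eq:adjoints}, or a direct summand of one, and suppose that $W\Phi A=0$. Then $WB'\cong WB[1]$. For small $a$, \eqref{eq:window} puts $WB$ and $WB'$ in a common $\D[u,v)$ with $v-u<\pi$. Hence $WB=WB'=0$. By \eqref{eq:images}, this proves the claim for the functors $\boxtimes$.

For $\iota_*$, let $W$ be the summand of $r$ belonging to the hyperplanes that miss the image of $\iota$. We find that $B$ is supported on the subcomplex of cubes crossed by none of these hyperplanes. By convexity, the image of $\iota$ is a union of components of this subcomplex. The summand of $B$ on the other components maps to $\iota_*A$ by zero, so it vanishes. This proves the claim.

The functor $\Phi$ is exact for the old system and kills no nonzero object. So $A_1,A_2\in\D[\psi-8a,\psi+8a)$, and $A_1\to A\to A_2$ is a short exact sequence in $\A_\psi$. Since $Z_{z'}\circ\Phi$ is a positive multiple of $e^{i\alpha'}Z_{z'}$, we have $\theta_\psi(A_1)\geq0$, and $\theta_\psi(A_2)<0$ unless $A_2=0$. If $A\in\F_\psi$ this forces $A_1=0$. If $A\in\T_\psi$ it forces $A_2=0$. This is the required exactness.
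\end{proof}

\begin{lem}\label{lem:start}
For $z\in\HH$ close to $2$, the deformations of the standard stability conditions form an admissible system.
\end{lem}
\begin{proof}
All basic functors are exact of degree $0$ for the standard conditions. As in the previous proof, it suffices to consider $\psi$ near $0$ and a cosheaf $A$. That proof applies to $q_*$. It also applies to $\iota_*$, $\boxtimes\mathsf v_j$ and $\boxtimes\mathsf o$, whose images are closed under subcosheaves.

For $\boxtimes\mathsf c$, write $e^{-i\psi}Z_z=\xi+i\theta$ and $(z+1)^{-1}=s-it$. Then $\xi\geq0$ on cosheaves, $0<s<\frac12$ and $t>0$. For $B=(B_0\leftarrow B_e\to B_1)$,
\[
\im\frac{e^{-i\psi}Z_z(B)}{z+1}=s\theta(B_0)+s\theta(B_1)+(1-2s)\theta(B_e)-t\big(\xi(B_0)+\xi(B_1)-2\xi(B_e)\big).
\]
If $A\in\F_\psi$ and $0\neq B\subseteq A\boxtimes\mathsf c$, the maps $B_e\to B_j$ are injective and this is negative. If $A\in\T_\psi$ and $B$ is a quotient of $A\boxtimes\mathsf c$, they are surjective and it is nonnegative. This proves exactness. For $\boxtimes\mathsf h_j$, write $z^{-1}=s-it$, with $0<s<1$ and $t>0$. The same argument applies to the expression $s\theta(B_j)+(1-s)\theta(B_e)-t(\xi(B_j)-\xi(B_e))$.
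\end{proof}

By Lemmas~\ref{lem:unique} and~\ref{lem:open}, the space of pairs consisting of a point of $\HH$ and an admissible system at it maps to $\HH$ by a local homeomorphism. The local inverses are Lipschitz. The next two lemmas keep the constant bounded along paths that move upwards.

\begin{lem}\label{lem:pure}
In an admissible system at $z$, a cosheaf $E$ whose stalks vanish outside dimension $k$ has $\mu_E=|z-1|^k|E|\,\delta_{k\arg(z-1)}$. Consequently $m\leq\max(1,|z-1|^d)\|\cdot\|$, and the objects of $\D[0,\pi)$ have homology in degrees $[-d-1,1]$.
\end{lem}
\begin{proof}
For $k=0$, $E$ is pushed forward from $Y^0$. For $k>0$, the unit $E\to f_*(rE\boxtimes\mathsf o)$ is split by averaging over the $k$ hyperplanes crossing a cube, so induction applies. Every cosheaf is built from cosheaves of this kind, which gives the bound on $m$. It also shows that cosheaves lie in $\D[-\eps,d\pi+\eps)$ for all $\eps>0$. The last assertion follows because a nonzero object receives a nonzero map from its top homology and has a nonzero map to its bottom homology, each placed in its own degree.
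\end{proof}

\begin{lem}\label{lem:monotone}
Consider a continuous family of admissible systems along a segment in $\HH$ with direction $v$, where $\im v>0$. Choose $t\in\R$ with $(1-it)v\in i\R_{>0}$. Then $m^{(t)}(E)$ is nondecreasing along the segment for every $E$. In particular, mass is nondecreasing along upward vertical segments.
\end{lem}
\begin{proof}
Work on a compact subsegment, where the family is Lipschitz and has bounded constant. Let $z'=z+hv$ with $h>0$ small, and let $A$ be a nonzero slice of $E$ of width $h$ at $z'$. At both $z$ and $z'$, the measure $\mu_A$ is supported in an interval of length $O(h)$. So at both points
\[
\log m^{(t)}(A)=\log|Z(A)|+t\arg Z(A)+O(h^2).
\]
By \eqref{eq:derivative} and (S3), the increase of this quantity from $z$ to $z'$ is
\[
h\re\Big((1-it)v\,\frac{Z_{z'}(rA)}{Z_{z'}(A)}\Big)+O(h^2).
\]
By \eqref{eq:window} the quotient is zero or has argument within $h$ of $[-\arg(z'-1),-\arg(z'+1)]$. So it lies in the closed lower half-plane for small $h$, and the main term is nonnegative. Sum over the slices, using additivity at $z'$ and subadditivity at $z$. We find that $m^{(t)}(E)$ at $z$ is at most $1+O(h^2)$ times its value at $z'$. Subdivide the segment and let $h\to0$.
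\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Lemma~\ref{lem:start} gives a continuous family of admissible systems over a small half-disc centred at $2$. Fix $z_0$ in it and a segment from $z_0$ to a point of larger imaginary part, with $t$ as in Lemma~\ref{lem:monotone}. Suppose that the family has been continued along the segment as far as $z$, and let $E\in\D[0,\pi)$ at $z$. By Lemma~\ref{lem:pure}, its homology lies in a fixed range. Since the system at $z_0$ is close to the standard one, $m^{(t)}(E)\geq c\|E\|$ at $z_0$, with $c>0$ independent of $E$, $Y$ and $z$. Lemma~\ref{lem:monotone} then gives $e^{|t|\pi}m(E)\geq c\|E\|$ at $z$. By shifting and slicing, this holds for all $E$.

Together with Lemma~\ref{lem:pure}, this bounds the constant independently of $z$. By Lemma~\ref{lem:open} the family continues along the whole segment. These continuations form a continuous family on $\{\im z>\im z_0\}$, by the usual monodromy argument. The families for different $z_0$ agree near $2$, hence wherever both are defined, by Lemma~\ref{lem:unique}. We obtain a continuous family on $\HH$. Let $\St_z$ be its member on $X$.

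A permutation of the coordinates of $\Omega$ preserves the norm, every $Z_z$ and the standard stability condition. By Lemma~\ref{lem:unique} it fixes $\St_z$ near $2$, and then on all of $\HH$ by connectedness.

Parts (i) and (ii) follow from Lemmas~\ref{lem:pure} and~\ref{lem:monotone}. By exactness, $m_y(f_*(A\boxtimes\mathsf h_j))=y\,m_y(A)\leq2^dy\|A\|$, which gives (iii). For (iv), the polynomial $y'\mapsto Z_{iy'}(E)$ has degree at most $d$, and by (i) it is bounded by $m_y(E)$ on $[0,y]$. Markov's inequality for polynomials gives
\[
|Z_{iy'}(E)-Z_{iy}(E)|\leq2d^2\,\frac{y-y'}{y}\,m_y(E).
\]
For $y'$ close to $y$, Proposition~\ref{prop:deform}, Lemma~\ref{lem:unique} and continuity give $\dist(\St_{iy},\St_{iy'})\leq4d^2(y-y')/y$. Integrating proves (iv).
\end{proof}

\section{Decomposition into finite pieces}\label{sec:pieces}

Fix $0<y\leq1$, and write $\D$, $Z$, $m$ for the data of $\St_{iy}$ on $\D(X)$. In this section $C$ denotes a constant that depends only on $y$, the action on $X$ and this stability condition, and that may change from line to line.

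\begin{prop}\label{prop:pieces}
For every $E\in\D$ and $\delta>0$, the object $E$ is built from elementary objects $R_j$ and objects $J_k$ such that
\[
\sum_jm(R_j)\leq m(E)+\delta\qquad\text{and}\qquad\sum_k\|J_k\|\leq\delta.
\]
\end{prop}

We filter $E$ so that each factor is concentrated near one level of a height, and repeat this with many independent heights. A set on which all these heights are nearly constant has small components, outside a rare exceptional set.

For an equivariant random set $S\subseteq X^0$, let $E_S$ be the restriction of $E$ to the full subcomplex on $S$. Let $\|E\|_{\partial S}$ be the part of the norm carried by cubes with vertices both in $S$ and outside $S$. The cone of $E_S\oplus E_{X^0\setminus S}\to E$ has norm $\|E\|_{\partial S}$. Suppose that $\nu\geq0$ is subadditive, additive on direct sums and at most $C\|\cdot\|$. Then
\begin{equation}\label{eq:cut}
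\nu(E_S)\leq\nu(E)+C\|E\|_{\partial S}.
\end{equation}

A \emph{weight} is a bounded $G$-invariant measurable real function $g$ on $X^0\times\Omega$. We evaluate it on a cube at the initial vertex, and put
\[
\|E\|_g=\Av\big(g(\sigma)\dim H_*(E_\sigma)\big),\qquad Z^g(E)=\Av\big(g(\sigma)\chi(E_\sigma)(iy-1)^{\dim\sigma}\big).
\]
The function $Z^g$ is additive on triangles. The next lemma uses it to control where the factors of a filtration lie.

\begin{lem}\label{lem:weight}
There is $\kappa>0$ with the following property. Call a weight $g\geq0$ \emph{slow} if $g(v)\leq(1+\kappa)g(v')$ whenever $v,v'$ lie in a common cube. If $g$ is slow and $E\in\D[\psi-\frac\pi4,\psi+\frac\pi4)$, then
\[
\|E\|_g\leq C\re\big(e^{-i\psi}Z^g(E)\big).
\]
Consequently, if an object $Q$ is built from objects $E_j\in\D[\psi-\frac\pi4,\psi+\frac\pi4)$, then $\sum_j\|E_j\|_g\leq C\|Q\|_g$.
\end{lem}
\begin{proof}
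Rotate so that $\psi=0$. Let $\nu$ be the integral of $\ell_\varphi$ over $\varphi\notin(-\frac{5\pi}4,\frac\pi4)$. Then $\nu(E)=0$. For any object $A$, the mass of $\mu_A$ outside $[-\frac\pi3,\frac\pi3]$ is at most $C\nu(A)$, so $m(A)\leq2\re Z(A)+C\nu(A)$. Apply this to $A=E_S$, and use \eqref{eq:cut} and (S3). We obtain constants $C_1,C_2$ with
\[
\|E\|_{1_S}\leq C_1\re Z^{1_S}(E)+C_2\|E\|_{\partial S}.
\]
Integrating over $S=\{g>s\}$, $s>0$, gives $\|E\|_g\leq C_1\re Z^g(E)+C_2\kappa\|E\|_g$. Take $\kappa=1/(2C_2)$. The consequence follows from the additivity of $Z^g$.
\end{proof}

Put $\rho(s)=\sqrt{s^2+s_0^2}$. The logarithmic derivatives of $\rho$ and $\rho''$ are bounded by $3/s_0$. Fix $s_0$ so large that, for every height $\beta$ and integer $u$, both $\rho(\beta-u)$ and its second difference in $u$ are slow.

\begin{lem}\label{lem:round}
Let $K$ be a sufficiently large integer and $\beta$ a height of size $L$. Let $Q\in\D[\psi-\eps_0,\psi+\eps_0)$, where $\eps_0=4^{-K-1}/L$. For each $k$ with $K<k\leq2K$, the object $Q$ is built from objects $Q^k_0,\dots,Q^k_L\in\D[\psi-C2^{-k},\psi+C2^{-k})$, in such a way that
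\[
\sum_{u}m(Q^k_u)\leq(1+C4^{-k})\,m(Q),\qquad\sum_{k=K+1}^{2K}2^{-k}\sum_{u}\|Q^k_u\|_{\rho(\beta-u)}\leq C\,m(Q).
\]
\end{lem}
\begin{proof}
Rotate so that $\psi=0$. Put $f_u=\rho(\beta-u)$ and $g_u=f_u-f_{u-1}$, so that $|g_u|\leq1$. Let $2^{-2K-1}\leq\eps\leq2^{-K}$ and $1\leq u\leq L$. Proposition~\ref{prop:deform} applies to the central charge $Z+i\eps\re Z^{g_u}$, whose imaginary part is
\[
\theta_u=\im Z+\eps\re Z^{g_u}.
\]
Let $B_u$ be the torsion part of $Q$ in $\A_0$ for this deformation. It maximizes $\theta_u$ among the subobjects of $Q$. Also $B_u\in\D_{\geq-C\eps}$ and $Q/B_u\in\D_{<C\eps}$.

The image $A$ of $B_u\to Q/B_{u+1}$ lies in $\D[-C\eps,C\eps)$. As $g_{u+1}-g_u$ is slow, Lemma~\ref{lem:weight} gives $\theta_{u+1}(A)\geq\theta_u(A)\geq0$. So $A=0$, that is, $B_u\subseteq B_{u+1}$. Put $B_0=0$, $B_{L+1}=Q$ and $Q_u=B_{u+1}/B_u$. These factors lie in $\D[-C\eps,C\eps)$, so their total mass is at most $\re Z(Q)/\cos(C\eps)$. For $\eps=2^{-k}$ we call them $Q^k_u$. This proves the first inequality.

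For the second, let $W(\eps)=\sum_{u=0}^L\re Z^{f_u}(Q_u)$. By Lemma~\ref{lem:weight}, $\sum_u\|Q_u\|_{f_u}\leq CW(\eps)$. Summation by parts gives
\[
e(\eps):=\eps\re Z^{f_L}(Q)-\sum_{u=1}^L\theta_u(B_u)=\eps W(\eps)-\sum_{u=1}^L\im Z(B_u).
\]
The subobjects $B_u$ obtained for $\eps$ compete in the maximization for $\eps/2$. Therefore
\begin{equation}\label{eq:telescope}
\tfrac{\eps}{2}W(\eps)\leq e(\eps)-e(\eps/2).
\end{equation}
It remains to show that $|e(\eps)|\leq Cm(Q)$, since \eqref{eq:telescope} then telescopes. As $B_u\in\D_{<\eps_0}$, we have $\im Z(B_u)\leq2\eps_0m(Q)$. Since $W(\eps)\geq0$, this gives $e(\eps)\geq-2m(Q)$.

For the upper bound, let $S=\{\beta<u\}$. Apply \eqref{eq:cut} to $\nu=\sum_n\ell_{2n\pi}$, computed in the deformed stability condition. Here $\nu\geq\theta_u$ and $\nu(Q)=\theta_u(B_u)$, so
\[
\theta_u(Q_S)\leq\theta_u(B_u)+C\|Q\|_{\partial S}.
\]
Next apply \eqref{eq:cut} to $\sum_n\ell_{(2n+1)\pi}$ in the original stability condition. This gives $-\im Z(Q_S)\leq\eps_0m(Q)+C\|Q\|_{\partial S}$. Combining the two estimates,
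\[
\theta_u(B_u)\geq\eps\re Z^{g_u1_S}(Q)-\eps_0m(Q)-C\|Q\|_{\partial S}.
\]
Sum over $u$. Each cube lies in $\partial S$ for at most $d$ values of $u$, and $\sum_{u>\beta}g_u=f_L-\rho(0)$. Hence $e(\eps)\leq\eps\rho(0)\re Z(Q)+Cm(Q)\leq Cm(Q)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pieces}]
Let $\delta>0$ be small. By slicing and rotating, it suffices to treat $Q\in\D[-\delta,\delta)$ and to obtain both errors at most $C\delta\,m(Q)$. Let $K$ be large. For $K<k\leq2K$ put
\[
w_k=\frac{C_02^k}{K},\qquad s_k=\frac{2w_k}{\delta}+2d,\qquad D_k=\big\lceil128^2(2s_k+1)^2\big\rceil,\qquad N_k=\Lambda D_k,
\]
where $C_0$ is a constant, independent of $K$ and $\delta$, fixed below. Let $L=384\max_kD_k$. As $K\to\infty$ we have $\min_kD_k\to\infty$ and
\begin{equation}\label{eq:cost}
\sum_kN_k4^{-k}\leq\frac{C}{K\delta^2}\longrightarrow0.
\end{equation}

We refine $Q$ in rounds, each using a new independent height of size $L$. Initially $Q$ is the only active piece. In a round, cut all active pieces into slices of width $\eps_0$, and set aside for good those that do not lie in $\D[-\frac\pi8,\frac\pi8)$. Apply Lemma~\ref{lem:round} to the others. Choose a single $k$ that minimizes the sum over these slices of $2^{-k}\sum_u\|Q^k_u\|_{\rho(\beta-u)}$. The factors for this $k$ are the new active pieces. Stop as soon as some $k$ has been chosen $N_k$ times. The choices of $k$ depend only on averages, so they are not random.

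For large $K$, all pieces lie in $\D[-\frac\pi4,\frac\pi4)$. By \eqref{eq:cost}, their total mass never exceeds $(1+\delta)m(Q)$. The sum of $m-\re Z$ over all final pieces is then at most $C\delta\,m(Q)$. On a piece that was set aside, $m\leq C(m-\re Z)$. So these pieces have total norm at most $C\delta\,m(Q)$.

Write $w,s,D,N$ for the parameters of the value of $k$ that stopped the process. Let $\beta_1,\dots,\beta_N$ be the heights of the rounds in which it was chosen; they are independent. Each final active piece $R$ descends, in the round of $\beta_n$, from a factor with some index $u_n(R)$. In that round the factors have total weighted norm at most $C2^km(Q)/K$. By the last assertion of Lemma~\ref{lem:weight}, passing to their final descendants multiplies this by at most a constant, however many rounds follow. This fixes $C_0$ so that
\begin{equation}\label{eq:confined}
\sum_R\|R\|_{\Delta_R}\leq w\,m(Q),\qquad\text{where }\Delta_R=\frac1N\sum_{n=1}^N|\beta_n-u_n(R)|.
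\end{equation}

Call a vertex $v$ \emph{bad} if some vertex $v'$ at distance $D$ satisfies $\frac1N\sum_n|\beta_n(v)-\beta_n(v')|\leq s$. For a given $v'$, this requires $|\beta_n(v)-\beta_n(v')|\leq2s$ for at least half of the $n$. By \eqref{eq:anti}, each of these independent events has probability at most $1/64$. Thus
\[
\mathbb P(v\text{ is bad})\leq\Lambda^D\,2^N\,64^{-N/2}\leq2^{-D}.
\]
Let $g(v)=(1+\kappa)^{-j/d}$, where $j$ is the distance from $v$ to the bad set. This weight is slow, and at each vertex it tends to $0$ in probability as $K\to\infty$. By Lemma~\ref{lem:weight} and dominated convergence, $\sum_R\|R\|_g\leq C\|Q\|_g\to0$. So for large $K$, the cubes with a bad vertex carry at most $\delta\,m(Q)$ of the total norm of the pieces $R$.

Let $S(R)$ be the set of vertices that are not bad and satisfy $\Delta_R\leq w/\delta+d$. A cube outside the full subcomplex on $S(R)$ has a bad vertex, or has $\Delta_R>w/\delta$ at its initial vertex. By \eqref{eq:confined}, the cones of the maps $R_{S(R)}\to R$ have total norm at most $2\delta\,m(Q)$. Hence the objects $R_{S(R)}$ have total mass at most $(1+C\delta)m(Q)$.

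Any two vertices of $S(R)$ satisfy $\frac1N\sum_n|\beta_n(v)-\beta_n(v')|\leq s$. Since they are not bad, they are not at distance $D$. So the components of the full subcomplex on $S(R)$ have diameter less than $D$ in $X$. By Lemma~\ref{lem:elementary}, each $R_{S(R)}$ is elementary. These are the required $R_j$. The $J_k$ are the cones and the pieces set aside.
\end{proof}

\section{The strong Atiyah conjecture}\label{sec:proof}

For the stability condition $\St_{iy}$, define the subadditive functions
\[
\lambda^y_n=\ell_{n\pi-\pi/2},\qquad s^y=\sum_n\ell_{n\pi}.
\]
Thus $\lambda_n^y(E)$ is the integral of $|\cos\varphi|$ against $\mu_E$ over $|\varphi-n\pi|\leq\frac\pi2$, and $s^y(E)=\int|\sin\varphi|\,d\mu_E$. In particular,
\begin{equation}\label{eq:lambda}
\Big|m_y-\sum_n\lambda^y_n\Big|\leq s^y,\qquad\Big|Z_{iy}-\sum_n(-1)^n\lambda^y_n\Big|\leq s^y.
\end{equation}

\begin{lem}\label{lem:elemlimit}
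If $R$ is elementary, then $s^y(R)\to0$ and $\sum_n|\lambda_n^y(R)-b_n(R)|\to0$ as $y\to0$. Moreover, $\sum_nb_n(R)\leq m_y(R)$ for all $0<y\leq1$.
\end{lem}
\begin{proof}
An object supported on $X^0$ is the sum of its shifted homology cosheaves. By Theorem~\ref{thm:stability}(ii), its measure is $\sum_nb_n\delta_{n\pi}$. A morphism with cone $A\in\N$ preserves each $b_n$. It changes $s^y$, and the sequence $(\lambda^y_n)_n$ in $\ell^1$, by at most $2m_y(A)$, which tends to $0$. The last assertion follows from \eqref{eq:lambda} and the monotonicity of $m_y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M$ be the cokernel of $T\colon\C[G]^a\to\C[G]^b$, where $T(e_j)=\sum_{k,g}T_{jk}(g)\,ge_k$. Choose a vertex $o$ and a finite convex subcomplex $B$ containing $o$ and all $g^{-1}o$ with $g$ in the support of $T$. The formula $(x,j)\mapsto\sum_{k,g}T_{jk}(g)\,(xg,k)$ defines a morphism of cosheaves
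\[
P_1=\bigoplus_{x\in G}\C_{xo}^{\,a}\longrightarrow P_0=\bigoplus_{x\in G}\C_{xB}^{\,b},
\]
because $xo\in xgB$. Let $E$ be its cone, which does not depend on $\omega$. As $B$ is contractible, the chain complex of $E$ over $\C[G]$ is homotopy equivalent to $T$. Therefore
\[
\dim_{\UO(G)}\big(\UO(G)\otimes_{\C[G]}M\big)=b_0(E)=b_1(E)+b-a,
\]
and we must show that $b_1(E)\in\frac1{\lcm(G)}\Z$.

Let $m_0$ be the decreasing limit of $m_y(E)$ as $y\to0$. Both $P_0$ and $P_1$ are elementary, by Lemma~\ref{lem:elementary}(i). Lemma~\ref{lem:elemlimit}, subadditivity and \eqref{eq:lambda} give
\begin{equation}\label{eq:E}
s^y(E)\to0,\qquad\sum_{n\neq0,1}\lambda^y_n(E)\to0,\qquad\lambda^y_0(E)+\lambda^y_1(E)\to m_0.
\end{equation}
Let $F\to E\to F'$ be the truncation triangle at $\pi/2$ for $\St_{iy}$. It depends on $y$, and $o(1)$ below refers to $y\to0$.

\emph{Step 1: $Z_0(F)\in\frac1{\lcm(G)}\Z$.} The object $E$ and the stability condition are invariant under finitary permutations of the coordinates of $\Omega$. So is $F$, up to isomorphism. By the Hewitt--Savage law, each $\dim H_n(F_\sigma)$ is an almost surely constant integer. Since $\|F\|<\infty$ and $|G_\sigma|$ divides $\lcm(G)$, only finitely many orbits of cubes contribute to
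\[
Z_0(F)=\sum_{\sigma\in G\backslash X}(-1)^{\dim\sigma}\frac{\chi(F_\sigma)}{|G_\sigma|}.
\]

\emph{Step 2: $Z_0(F)=-m_y(F)+o(1)$ and $Z_0(F')=m_y(F')+o(1)$.} For $0<y'\leq y$,
\[
m_0\leq m_{y'}(E)\leq m_{y'}(F)+m_{y'}(F')\leq m_y(F)+m_y(F')=m_y(E)=m_0+o(1).
\]
In particular $m_{y'}(F)=m_y(F)+o(1)$. This estimate and the following ones are uniform in $y'$. Computed in $\St_{iy'}$, the function
\[
\gamma(\psi)=\ell_\psi(F)+\ell_\psi(F')-\ell_\psi(E)
\]
is nonnegative and has integral $2(m_{y'}(F)+m_{y'}(F')-m_{y'}(E))=o(1)$. Its periodization is
\[
\sum_n\gamma(\psi+n\pi)=\int|\sin(\varphi-\psi)|\,d(\mu_F+\mu_{F'}-\mu_E),
\]
which is Lipschitz with constant $2m_1(E)$. So the periodization is uniformly $o(1)$. Take $\psi=0$ and $\psi=-\pi/2$, and use \eqref{eq:E}. We find that $s^{y'}$ and $\sum_{n\neq0,1}\lambda_n^{y'}$ are $o(1)$ on both $F$ and $F'$.

Put $c=\exp(-1/(8d^2))$. For $y'\in[cy,y]$, Theorem~\ref{thm:stability}(iv) gives $F\in\D_{\geq\pi/4}$ for $\St_{iy'}$. Hence $\lambda^{y'}_0(F)\leq s^{y'}(F)=o(1)$, and \eqref{eq:lambda} yields
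\[
Z_{iy'}(F)=-m_y(F)+o(1)\qquad\text{for all }y'\in[cy,y].
\]
The polynomial $x\mapsto Z_{ixy}(F)+m_y(F)$ has degree at most $d$ and is uniformly $o(1)$ on the fixed interval $[c,1]$. So its value at $0$ is $o(1)$. This proves the first assertion.

For the second, $\lambda_1^y(F')=0$ gives $Z_{iy}(F')=m_y(F')+o(1)$. Both $Z_{iy}(E)-Z_0(E)$ and $Z_{iy}(F)-Z_0(F)$ are $o(1)$. By additivity, so is $Z_{iy}(F')-Z_0(F')$.

\emph{Step 3: bounds on the Betti numbers of $F$ and $F'$.} Fix $y$, and apply Proposition~\ref{prop:pieces} to $F$ and to $F'$. Use Lemma~\ref{lem:elemlimit} and \eqref{eq:euler}, and let $\delta\to0$. This gives
\begin{equation}\label{eq:total}
\sum_nb_n(F)\leq m_y(F),\qquad\sum_nb_n(F')\leq m_y(F').
\end{equation}
For fixed $\delta$, let $R$ run over the elementary pieces of both decompositions. Then $\sum_R\sum_nb_n(R)\leq m_y(E)+2\delta$. On the other hand, $E$ is built from all the pieces. Apply the subadditive function $\lambda^{y'}_0+\lambda^{y'}_1$ and let $y'\to0$. By \eqref{eq:E} and Lemma~\ref{lem:elemlimit},
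\[
m_0\leq\sum_R\big(b_0(R)+b_1(R)\big)+2^{d+1}\delta.
\]
Subtract, use the subadditivity of each $b_n$, and let $\delta\to0$. We obtain
\begin{equation}\label{eq:others}
\sum_{n\neq0,1}\big(b_n(F)+b_n(F')\big)\leq m_y(E)-m_0=o(1).
\end{equation}

\emph{Step 4: conclusion.} By \eqref{eq:euler}, \eqref{eq:others} and Step 2, $b_1(F)-b_0(F)=m_y(F)+o(1)$. By \eqref{eq:total}, $b_1(F)+b_0(F)\leq m_y(F)$. So $b_0(F)=o(1)$. In the same way $b_1(F')=o(1)$. The long exact sequence of the triangle gives
\[
|b_1(E)-b_1(F)|\leq b_2(F')+b_1(F')=o(1).
\]
Hence $b_1(E)=-Z_0(F)+o(1)$. By Step 1, the fixed number $b_1(E)$ is a limit of elements of the closed set $\frac1{\lcm(G)}\Z$, and so belongs to it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cubulated}]
A cube complex with a proper cocompact action is uniformly locally finite. Each finite subgroup fixes a point, so finite subgroups have bounded order. Thus Theorem~\ref{thm:main} applies to $G$. For a torsion-free group, the strong Atiyah conjecture over $\C$ holds if and only if the division closure of $\C[G]$ in $\UO(G)$ is a division ring \cite[Lemma 10.39]{Luck}.
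\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:extension}]
We use the following result of Linnell \cite{Lin}, in the form given in \cite[Section 2]{LS}. If $\lcm(G)$ is finite, $G/N$ is elementary amenable, and the preimage of every finite subgroup of $G/N$ satisfies the strong Atiyah conjecture over $\C$, then so does $G$.

Let $N$ act properly on $X$, and let $H$ be such a preimage, with $[H:N]=n$. Then $H$ embeds in $N\wr\operatorname{Sym}(n)$, which acts properly on the uniformly locally finite CAT(0) cube complex $X^n$. Theorem~\ref{thm:main} applies to $H$.
\end{proof}

\section{Further comments and conjectures}\label{sec:comments}

The bound on the dimension is essential to our argument. It controls the constants in Theorem~\ref{thm:stability}, and it allows the extrapolation to $z=0$ in Step 2. The bound on the valence is used only to produce elementary pieces, in Lemma~\ref{lem:elementary} and in the estimate of the bad set in Section~\ref{sec:pieces}. We do not know how to remove it. We have also not treated infinite stabilizers, so Theorem~\ref{thm:main} does not contain the results of \cite{SP,Gr}. The following statement would generalize both our theorem and the permanence theorem of \cite{SP}.

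\begin{conj}
Let $G$ be a countable group with finite $\lcm(G)$ that acts on a finite-dimensional CAT(0) cube complex with finite edge stabilizers. If every vertex stabilizer satisfies the strong Atiyah conjecture over $\C$, then so does $G$.
\end{conj}

Step 1 shows only that the dimensions of the stalks of $F$ are not random. If $F$ itself descends to a complex of non-random cosheaves, its stalks are representations of finite subgroups. This suggests a refinement of Theorem~\ref{thm:main}, namely the algebraic Atiyah conjecture for the same groups.

\begin{conj}
Let $G$ be as in Theorem~\ref{thm:main}, and let $\mathcal R_{\C[G]}$ be the $*$-regular closure of $\C[G]$ in $\UO(G)$. Then $K_0(\mathcal R_{\C[G]})$ is generated by modules induced from finite subgroups of $G$.
\end{conj}

\end{document}
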